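\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kL}{\mathfrak{k}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Cohomology and the first eigenvalue]{Cohomology and the first eigenvalue of hyperbolic manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

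\begin{abstract}
We show that in large dimensions a closed hyperbolic manifold with positive first Betti number cannot have a nearly optimal spectral gap. In dimension $n$ its first eigenvalue is $O(n\log n)$, whereas the spectrum of hyperbolic space begins at $(n-1)^2/4$. The bound is sharp up to the logarithm. For complex hyperbolic manifolds we prove a similar bound in the presence of a holomorphic form with unitary coefficients, and it depends only logarithmically on the rank of the coefficients. As an application, the ball quotients attached to division algebras of large prime degree have no covering of degree at most $e^{cn}$, congruence or not, with positive first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected manifold which is either real hyperbolic of dimension $n$ or complex hyperbolic of complex dimension $n$, where $n\geq 2$. We normalize the sectional curvature to be $-1$ in the first case and the holomorphic sectional curvature to be $-4$ in the second. Let $\lambda_1(X)$ be the smallest positive eigenvalue of the Laplacian on functions. The spectrum of the universal covering begins at
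\[
\lambda_0=(n-1)^2/4\quad\text{resp.}\quad\lambda_0=n^2 .
\]
In a fixed dimension one has $\lambda_1(X)\leq\lambda_0+o(1)$ as the volume tends to infinity \cite{Cheng}, and it is a basic problem to decide which manifolds come close to this bound. Hide and Magee \cite{HM} proved that certain surfaces of large genus do. So in dimension two a nearly optimal gap is compatible with a large first Betti number. Here we settle, for all large $n$, the question whether a manifold with $b_1(X)>0$ can have a nearly optimal gap. It cannot, and even the order of magnitude of $\lambda_1(X)$ is smaller.

\begin{thrm}\label{ThReal}
There is an absolute constant $C$ such that every closed real hyperbolic manifold $X$ of dimension $n\geq 2$ with $b_1(X)>0$ satisfies
\[
\lambda_1(X)\leq C\,n\log n .
\]
\end{thrm}

Nothing is assumed about the volume, the injectivity radius or the arithmeticity of $X$. The bound is sharp up to the factor $\log n$. Indeed, for every $n\geq3$ Millson \cite{Millson} found closed congruence manifolds with $b_1>0$, and these satisfy $\lambda_1\geq(2n-3)/4$ by a theorem of Burger and Sarnak \cite{BS}. By Cheeger's inequality, the manifolds in Theorem \ref{ThReal} have Cheeger constant $O(\sqrt{n\log n})$, while that of hyperbolic space is $n-1$.

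In the complex case we can treat forms of higher degree and coefficients of exponentially large rank. For a unitary representation $\rho$ of $\Gamma=\pi_1(X)$ let $E_\rho$ be the associated flat bundle.

\begin{thrm}\label{ThComplex}
There is an absolute constant $C$ with the following property. Let $X$ be a closed complex hyperbolic manifold of complex dimension $n\geq2$, let $\rho$ be a unitary representation of $\Gamma$ of dimension $N\leq 2^n$, and let $1\leq p\leq n/2$. If there is a non-zero holomorphic $p$-form on $X$ with values in $E_\rho$, then
\[
\lambda_1(X)\leq C\,n\log\left(N\binom{n+1}{p}\right).
\]
\end{thrm}

By the Hodge decomposition, $H^1(\Gamma,\rho)\neq0$ yields a holomorphic $1$-form with values in $E_\rho$ or $E_{\bar\rho}$. It therefore implies $\lambda_1(X)\leq Cn\log(N(n+1))$.

Read in the other direction, Theorem \ref{ThComplex} is a vanishing theorem whose only hypothesis concerns the Laplacian on functions. It applies to the following manifolds. Let $F$ be a totally real field and let $E$ be a totally imaginary quadratic extension of $F$. Let $D$ be a central division algebra over $E$ of prime degree $n+1\geq3$, with an involution $*$ which induces the non-trivial automorphism of $E/F$. Assume that $\bG=\SU(D,*)$ is isomorphic to $\SU(n,1)$ at one real place of $F$ and is compact at the others. The quotient of the ball by a torsion-free congruence subgroup of $\bG(F)$ is closed, and we call it a \emph{Kottwitz manifold}, see \cite{Kottwitz}. Clozel \cite{Clozel1} proved that these manifolds have $b_1=0$. It is a well-known open problem whether this remains true for their finite coverings which are not defined by congruence conditions.

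\begin{thrm}\label{ThKott}
There is an absolute constant $c>0$ such that the following holds for every Kottwitz manifold $X$ of complex dimension $n\geq1/c$, with fundamental group $\Gamma$.
\begin{enumerate}
\item If $\rho$ is a unitary representation of $\Gamma$ of dimension at most $e^{cn}$, then $H^1(\Gamma,\rho)=0$ and $H^0(X,\Omega^p\otimes E_\rho)=0$ for $1\leq p\leq cn$.
\item Every covering of $X$ of degree at most $e^{cn}$ has $b_1=0$ and $h^{p,0}=0$ for $1\leq p\leq cn$.
\item Every isometric action of $\Gamma$ on a Euclidean space of dimension at most $e^{cn}$ has a fixed point, and every unitary representation of dimension at most $e^{cn/2}$ is infinitesimally rigid.
\end{enumerate}
\end{thrm}

Two larger problems are not solved here. We do not decide whether real hyperbolic manifolds with $b_1=0$ can have $\lambda_1$ of order $n^2$. We also obtain nothing about coverings of Kottwitz manifolds of degree greater than $e^{cn}$.

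We now compare these results with earlier work. The upper bounds for $\lambda_1$ which come from comparison geometry \cite{Cheng} always exceed $\lambda_0$. Eigenvalues of order $n$ were constructed by Burger, Li and Sarnak \cite{BLS}, but in congruence towers rather than on a given manifold. Bounds for eigenvalues from the spectral expansion of products of eigensections are the subject of the bootstrap method of Bonifacio and Hinterbichler \cite{BH}. It gives very precise results in real dimensions two and three \cite{KMP}, \cite{BKMP}. As in these papers, we expand the pointwise norm of an automorphic form, but our estimates are uniform in the dimension. For Kottwitz manifolds, Klingler \cite{Klingler} proved rigidity for representations of dimension less than $n$ by means of the vanishing of symmetric differentials. His result is not restricted to unitary representations. For unitary ones, Theorem \ref{ThKott} replaces this linear range by an exponential one.

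The proofs have two steps. Let $e$ be the square of the pointwise norm of the given form. In the first step we show that the part of $e$ which lies above the eigenvalue $tn$ decays exponentially in $t$ for $t=O(n)$, at a rate which does not depend on $n$ or $X$. For a fixed manifold, exponential decay of this kind goes back to Sarnak \cite{Sarnak} and to Bernstein and Reznikov \cite{BR}. The uniformity comes from the positivity of certain Taylor coefficients of spherical means. Hence, if $\lambda_1(X)$ is large, then $e$ is constant up to an error which is very small together with many derivatives.

In the second step we show that this is impossible. In the real case, a harmonic form of constant length would define a family of parallel minimal hypersurfaces. Such families do not exist in hyperbolic space by the work of Cartan \cite{Cartan}. We give a proof which uses a bounded number of derivatives, and which therefore tolerates polynomially small errors. In the complex case we make Calabi's polarization argument \cite{Calabi} quantitative, by comparing the trace and the Hilbert--Schmidt norm of an operator of small rank.

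Section \ref{secpr} contains the notation and two elementary facts about the Laplacian. The first step is carried out in section \ref{secnorm}. Theorems \ref{ThReal} and \ref{ThComplex} are proved in sections \ref{secreal} and \ref{seccomplex}. In section \ref{seckott} we deduce a lower bound for the first eigenvalue of a Kottwitz manifold from Clozel's base change theorem and obtain Theorem \ref{ThKott}. Only this last section uses arithmetic.

\section{Preliminaries}\label{secpr}

Throughout, $C$ denotes positive absolute constants which may change from line to line.

\subsection{}
Write $X=\Gamma\backslash G/K$, where $G$ is the isometry group of real hyperbolic space or $G=\PU(n,1)$. Except in section \ref{seckott}, we give $X$, $\Gamma\backslash G$ and all spheres their invariant probability measures. The $L^2$-norm is denoted by $\|\cdot\|$ and the pointwise norm by $|\cdot|$. The Laplacian $\Delta$ is non-negative.

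Let $\gL=\kL\oplus\pL$ be the Cartan decomposition, and extend the metric on $\pL$ to an invariant form on $\gL$. Let $\Omega$ be the corresponding Casimir element of $G$, and let $\Omega_K\geq0$ be that of $K$. For an orthonormal basis $(X_i)$ of $\pL$ one has
\begin{equation}\label{Casimir}
-\sum_iX_i^2=-\Omega+\Omega_K .
\end{equation}
If a function $u$ on $X$ is lifted to $\Gamma\backslash G$, the components of $\nabla^mu$ are the functions $X_{i_1}\cdots X_{i_m}u$.

\begin{lem}\label{LemDer}
For $u\in C^\infty(X)$, for a harmonic $1$-form $\omega$ and for $m\geq1$ one has
\[
\|\nabla^mu\|^2\leq\big\langle(\Delta+4m(m+n))^mu,u\big\rangle,\qquad
\|\nabla^m\omega\|^2\leq(4m(m+n))^m\|\omega\|^2 .
\]
\end{lem}

\begin{proof}
The operator $\Omega_K$ acts on $\pL$ by $n-1$ resp. $2n+2$. Let $\rho_K$ be the half-sum of the positive roots of $\kL$. Every weight $\beta$ of $\pL_\C$ satisfies $|\beta|\leq2$ and $2\langle\beta,\rho_K\rangle\leq4n$. A highest weight $\mu$ of $\pL_\C^{\otimes i}$ is a sum of $i$ such weights. So the eigenvalues $|\mu|^2+2\langle\mu,\rho_K\rangle$ of $\Omega_K$ on $\pL^{\otimes i}$ are at most $4i(i+n)$.

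Let $S$ be a tensor of rank $i\leq m$ whose components are eigenfunctions of $-\Omega$ with eigenvalue $\lambda$. Then \eqref{Casimir} gives $\|\nabla S\|^2\leq(\lambda+4m(m+n))\|S\|^2$. Since $\Omega$ is central, the components of $\nabla S$ have the same eigenvalue, and we can iterate. This proves the first inequality for eigenfunctions $u$. The general case follows because the eigenspaces of $\Omega$ are orthogonal. For $\omega$ we have $\lambda=0$ by Kuga's lemma.
\end{proof}

\subsection{}\label{subsmean}
Given $x\in X$, we identify the universal covering with the unit ball of $\R^n$ in the Klein model, resp. with the unit ball of $\C^n$, such that the origin lies over $x$. The sphere of radius $r$ about the origin has Euclidean radius $\tanh r$, and we put $y=\tanh^2r$. In the real case, with coordinates $v_a$ and $\mathcal E=\sum v_a\partial_a$, one has
\begin{equation}\label{LapReal}
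-\Delta=(1-|v|^2)\Big(\sum_a\partial_a^2-\mathcal E(\mathcal E+1)\Big).
\end{equation}
In the complex case one has $-\Delta=4(1-|z|^2)\sum_{a,b}(\delta_{ab}-z_a\bar z_b)\partial_a\bar\partial_b$. Thus the radial part $L$ of $-\Delta$ is given by
\[
Ly^j=
\begin{cases}
(1-y)\big(2j(2j+n-2)y^{j-1}-2j(2j+1)y^j\big)&\text{in the real case},\\
(1-y)\big(4j(j+n-1)y^{j-1}-4j^2y^j\big)&\text{in the complex case}.
\end{cases}
\]
In both cases $Ly^j$ is a combination of $y^{j-1}$, $y^j$ and $y^{j+1}$, and the absolute values of the coefficients have sum at most $16j(j+n)$.

For a real-analytic function $e$ on $X$ let $M_ye(x)$ be the mean of its lift over the sphere with parameter $y$. The operator $M_y$ is a contraction of $L^2(X)$. Near $y=0$ there is an expansion
\begin{equation}\label{Taylor}
M_ye(x)=\sum_{j\geq0}e_j(x)y^j .
\end{equation}
Averaging over $K$ commutes with $\Delta$. Hence
\begin{equation}\label{Iterate}
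(-\Delta)^ke=\sum_{j=0}^k(L^ky^j)(0)\,e_j,\qquad |(L^ky^j)(0)|\leq(16k(k+n))^k .
\end{equation}
For the inequality, note that $L$ lowers degrees by at most one, so monomials of degree greater than $k$ can be discarded at every step.

\section{Pointwise norms of harmonic forms}\label{secnorm}

We first show that a bound for the coefficients in \eqref{Taylor}, together with a large spectral gap, makes a function almost constant. Then we verify the bound for the norms of our forms.

\begin{prop}\label{PropConst}
Let $e$ be a real-analytic function on $X$ such that
\begin{equation}\label{Hyp}
\|e_j\|\leq\Lambda\,2^j\|e\|\quad\text{for all }j\geq0 .
\end{equation}
Let $k\geq1$ be an integer and put $T=32k(k+n)$. Assume that $\lambda_1(X)\geq\theta T$ with $\theta\geq1$. Then $u=e-\int_Xe$ satisfies
\[
\|\nabla^mu\|\leq2\Lambda\,(2T)^{m/2}\,\theta^{-k/2}\|e\|\qquad\text{for }0\leq m\leq k .
\]
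\end{prop}

\begin{proof}
By \eqref{Iterate} and \eqref{Hyp} we have $\|\Delta^ku\|\leq2\Lambda T^k\|e\|$. The function $u$ is orthogonal to the constants, and $4m(m+n)\leq\lambda_1(X)$. So Lemma \ref{LemDer} gives
\[
\|\nabla^mu\|\leq2^{m/2}\|\Delta^{m/2}u\|\leq2^{m/2}(\theta T)^{m/2-k}\|\Delta^ku\| .
\]
It remains to note that $m/2-k\leq-k/2$.
\end{proof}

\begin{lem}\label{LemReal}
Let $X$ be real hyperbolic and let $\omega$ be a real harmonic $1$-form. Then $e=|\omega|^2$ satisfies \eqref{Hyp} with $\Lambda=Cn$.
\end{lem}

\begin{proof}
Fix $x$, and let $f$ be the primitive of $\omega$ on the ball with $f(0)=0$. It is harmonic. Write its Taylor series as $\sum_{l,j}|v|^{2j}f_{l,j}(v)$, where $f_{l,j}$ is a Euclidean harmonic polynomial which is homogeneous of degree $l$. By \eqref{LapReal},
\[
(2j+2)(2j+2l+n)f_{l,j+1}=(l+2j)(l+2j+1)f_{l,j}.
\]
Thus $f_{l,j}=c_{l,j}f_{l,0}$ with $c_{l,j}\geq0$, and the series $\sum_jc_{l,j}y^j$ converges for $|y|<1$. By analytic continuation in the radius, the component of degree $l$ of $f$ on any sphere $|v|^2=y<1$ is $\sum_jc_{l,j}y^jf_{l,0}$. Parseval's identity now shows that the mean of $f^2$ over this sphere is
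\[
\Phi(x,y)=\sum_{l}y^l\Big(\sum_jc_{l,j}y^j\Big)^2\int_{S^{n-1}}f_{l,0}^2=\sum_jb_j(x)y^j,\qquad b_j(x)\geq0 .
\]
In particular $b_j(x)\leq(4/3)^j\Phi(x,3/4)$.

From $-\Delta(f^2)=2e$ we get $L\Phi=2M_ye$. We integrate this radial equation and find
\[
\Phi(x,\tanh^2r)=2\int_0^r\int_0^t\Big(\frac{\sinh s}{\sinh t}\Big)^{n-1}M_{\tanh^2s}\,e(x)\,ds\,dt .
\]
The $L^2$-norm of the right hand side is at most $r^2\|e\|$. Therefore $\|b_j\|\leq C(4/3)^j\|e\|$. Finally, $L\Phi=2M_ye$ expresses $2e_j$ as a combination of $b_{j-1}$, $b_j$ and $b_{j+1}$ whose coefficients have absolute value at most $16(j+1)(j+1+n)$. This gives $\|e_j\|\leq Cn2^j\|e\|$.
\end{proof}

Now let $X$ be complex hyperbolic and let $\alpha$ be a holomorphic $p$-form with values in $E_\rho$. On the ball, $\alpha=\sum_I\alpha_Idz_I$ with holomorphic $\C^N$-valued functions $\alpha_I$. Put $|\alpha|_0^2=\sum_I|\alpha_I|^2$, and let $\iota$ be the contraction with $\sum z_a\partial_a$. The dual metric is proportional to $(1-|z|^2)(\delta_{ab}-z_a\bar z_b)$. So, up to a constant factor which plays no role, $e=|\alpha|^2$ is given by
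\begin{equation}\label{Norm}
e=(1-|z|^2)^p\big(|\alpha|_0^2-|\iota\alpha|_0^2\big).
\end{equation}

\begin{lem}\label{LemComplex}
The function \eqref{Norm} satisfies \eqref{Hyp} with $\Lambda=2^{2p+1}$.
\end{lem}

\begin{proof}
Homogeneous holomorphic polynomials of different degrees are orthogonal on spheres. So the spherical means of $|\alpha|_0^2$ and $|\iota\alpha|_0^2$ are power series $\sum b_jy^j$ and $\sum b_j'y^j$ with non-negative coefficients. Since $|\iota\alpha|_0\leq|z|\,|\alpha|_0$, we have $|\iota\alpha|_0^2\leq|\alpha|_0^2\leq2^{p+1}e$ on the sphere $|z|^2=1/2$. Hence
\[
|b_j-b_j'|\leq2^{p+1}2^jM_{1/2}e .
\]
The claim follows from $M_ye=(1-y)^p\sum_j(b_j-b_j')y^j$.
\end{proof}

\section{The real hyperbolic case}\label{secreal}

In this section $X$ is real hyperbolic, $\omega$ is a real harmonic $1$-form, $e=|\omega|^2$ and $u=e-1$. The following local statement says that $e$ cannot be too close to $1$.

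\begin{prop}\label{PropLocal}
There is an absolute constant $m_0$ with the following property. For every $a\geq1$ there is $b\geq1$, independent of $n$, $X$ and $\omega$, such that at no point of $X$ one has
\begin{equation}\label{Point}
|\nabla^m\omega|\leq n^a\quad\text{and}\quad|\nabla^mu|\leq n^{-b}\qquad\text{for all }0\leq m\leq m_0 .
\end{equation}
\end{prop}

\begin{proof}
Let $V$ be the vector field dual to $\omega$. The endomorphism $A=\nabla V$ is symmetric and trace free. Since the curvature is $-1$,
\begin{equation}\label{Codazzi}
(\nabla_YA)Z-(\nabla_ZA)Y=\langle Y,V\rangle Z-\langle Z,V\rangle Y .
\end{equation}
We use an orthonormal frame and sum over repeated indices. The trace of \eqref{Codazzi} is $\nabla_kA_{kj}=-(n-1)V_j$, and the Ricci identity gives $\nabla_k\nabla_iA_{kj}=\nabla_i\nabla_kA_{kj}-nA_{ij}$. The divergence of \eqref{Codazzi} is $\nabla_k\nabla_kA_{ij}=\nabla_k\nabla_iA_{kj}-A_{ij}$. Together these give
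\begin{equation}\label{Bochner}
\nabla^*\nabla A=2nA .
\end{equation}

Consider contractions of tensor products of the metric, of tensors $\nabla^m\omega$, and of at least one tensor $\nabla^mu$, where $m\geq0$. We write $S\equiv S'$ if $S-S'$ is a linear combination of such contractions whose shape is independent of $n$ and whose coefficients are polynomials in $n$. This relation is preserved by tensor products with the $\nabla^m\omega$, by contractions, and by covariant differentiation. Put
\[
P=\Id-V\otimes V,\qquad B=A^2-P .
\]
We have $AV=\frac12\nabla u\equiv0$ and $BV\equiv0$. Differentiating the first relation and then using \eqref{Codazzi}, we get
\begin{equation}\label{Riccati}
(\nabla_YA)V\equiv-A^2Y,\qquad\nabla_VA\equiv-B,\qquad\nabla_VB\equiv-AB-BA .
\end{equation}
Since $\tr A=0$, it follows that $\tr B\equiv0$, that is,
\begin{equation}\label{NormA}
|A|^2\equiv n-1 .
\end{equation}
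We differentiate \eqref{NormA} twice along $V$. This gives first $\tr(AB)\equiv0$ and then $\tr B^2+2\tr(A^2B)\equiv0$. Now $A^2=B+P$ and $\tr(PB)=\tr B-\langle BV,V\rangle\equiv0$. Therefore
\begin{equation}\label{NormB}
|B|^2\equiv0 .
\end{equation}
Finally we apply $\Delta$ to \eqref{NormA} and \eqref{NormB}. With \eqref{Bochner} we obtain
\begin{equation}\label{Grad}
|\nabla A|^2\equiv2n(n-1),\qquad|\nabla B|^2\equiv\langle B,\nabla^*\nabla B\rangle .
\end{equation}

Let $m_0$ bound the orders of all derivatives of $\omega$ and $u$ which occur in these finitely many relations, including their error terms. Suppose that \eqref{Point} holds at a point, and put $\delta=n^{-b}$. In the rest of the proof $a'$ denotes constants which depend only on $a$. A contraction increases the norm by a factor of at most $\sqrt n$. So each of the relations above holds at our point up to an error $n^{a'}\delta$. By \eqref{NormB} and \eqref{Grad},
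\[
|B|\leq n^{a'}\delta^{1/2},\qquad|\nabla B|\leq n^{a'}\delta^{1/4}.
\]

Write $\approx$ for equality at this point up to an error $n^{a'}\delta^{1/4}$. Let $A'$ be the compression of $A$ to $V^\perp$. Since $AV\approx0$ and $B\approx0$, we have $A\approx A'$ and $(A')^2\approx\Id$ on $V^\perp$. By \eqref{Codazzi}, the trilinear form
\[
S(Y,Z,W)=\langle(\nabla_YA)Z,W\rangle,\qquad Y,Z,W\in V^\perp,
\]
is symmetric. As $\langle(\nabla_YP)Z,W\rangle=0$, the relation $\nabla B\approx0$ gives
\[
S(Y,A'Z,W)\approx-S(Y,Z,A'W)
\]
for unit vectors in $V^\perp$. By symmetry, moving $A'$ between any two arguments changes the sign. Thus
\[
S(A'Y,Z,W)\approx-S(Y,A'Z,W)\approx S(Y,Z,A'W)\approx-S(A'Y,Z,W).
\]
Since $(A')^2\approx\Id$, we conclude that $S\approx0$. By \eqref{Riccati}, the remaining components of $\nabla A$ are $\nabla_VA\approx0$ and $(\nabla_YA)V\approx-Y$ for unit vectors $Y\in V^\perp$. Consequently $|\nabla A|^2\approx2(n-1)$. Comparison with \eqref{Grad} gives $2(n-1)^2\leq n^{a'}\delta^{1/4}$, which is false for $b\geq4a'$.
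\end{proof}

\begin{proof}[Proof of Theorem \ref{ThReal}]
Choose a real harmonic $1$-form $\omega$ with $\|\omega\|=1$, so that $\int_Xe=1$. Let $k=\max(m_0,\lceil\log n\rceil)$. Then $T=32k(k+n)\leq Cn\log n$. Suppose that $\lambda_1(X)\geq\theta T$ with $\theta\geq1$. By Proposition \ref{PropConst} and Lemma \ref{LemReal},
\[
\|\nabla^mu\|\leq n^{C-\frac12\log\theta}\|e\|,\qquad0\leq m\leq m_0 .
\]
If $\theta$ is large, the case $m=0$ gives $\|e\|\leq1+\|e\|/2$, so $\|e\|\leq2$. By Lemma \ref{LemDer} we also have $\|\nabla^m\omega\|\leq n^C$ for $m\leq m_0$.

By Chebyshev's inequality there is a point at which each of the $2m_0+2$ functions $|\nabla^m\omega|$ and $|\nabla^mu|$ is at most $2\sqrt{m_0+1}$ times its $L^2$-norm. There \eqref{Point} holds with an absolute constant $a$ and with $b=\frac12\log\theta-C$. This contradicts Proposition \ref{PropLocal} if $\theta$ is a sufficiently large absolute constant.
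\end{proof}

\section{The complex hyperbolic case}\label{seccomplex}

In this section $X$ is complex hyperbolic. Let $S$ be the unit sphere of $\C^n$, and write $z\cdot\zeta=\sum z_a\zeta_a$. Let $d_i=\binom{n+i-1}{i}$ be the dimension of the space of homogeneous polynomials of degree $i$ on $\C^n$. By Schur's lemma, an $i$-linear form $t$ on $\C^n$ satisfies
\begin{equation}\label{Schur}
\int_S|t(z,\dots,z)|^2dz\leq|t|^2/d_i ,
\end{equation}
with equality if $t$ is symmetric.

For a real-analytic function $u$ on $X$ and $g\in G$, let $\tilde u_g(z,\zeta)$ be the holomorphic germ at $(0,0)$ with $\tilde u_g(z,\bar z)=u(gz)$. We need to express its Taylor coefficients by covariant derivatives.

\begin{lem}\label{LemPol}
There are polynomials $U_{i,l}(g;z,\zeta)$, $g\in\Gamma\backslash G$, of bidegree $(i,l)$ in $(z,\zeta)$, such that
\begin{equation}\label{Polar}
\tilde u_g(z,\zeta)=\sum_{i,l\geq0}U_{i,l}(g;z,\zeta)\,(1-z\cdot\zeta)^{-i}
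\end{equation}
as power series, and such that
\[
\|U_{i,i}\|_{L^2(\Gamma\backslash G\times S\times S)}\leq\frac{\|\nabla^{2i}u\|}{n^i\,i!}.
\]
If $\int_Xu=0$, the integral of each $U_{i,l}$ over $\Gamma\backslash G$ vanishes.
\end{lem}

\begin{proof}
For $\xi,\zeta\in\C^n$ consider the elements
\[
Y_+(\xi)=\begin{pmatrix}0&\xi\\0&0\end{pmatrix},\qquad Y_-(\zeta)=\begin{pmatrix}0&0\\\zeta^t&0\end{pmatrix}
\]
of $\pL_\C\subset\mathfrak{sl}_{n+1}(\C)$. The vector $Y_+(\xi)+Y_-(\bar\xi)$ lies in $\pL$ and has length $|\xi|$. The action of $\SU(n,1)$ on pairs $(z,\bar z)$ extends to a local holomorphic action of $\SL_{n+1}(\C)$ on pairs $(z,w)$. For this action,
\[
\exp Y_+(\xi)\,(z,w)=\Big(z+\xi,\frac{w}{1+\xi\cdot w}\Big),\qquad
\exp Y_-(\zeta)\,(z,w)=\Big(\frac{z}{1+z\cdot\zeta},w+\zeta\Big).
\]
The function $h\mapsto u(gh)$ extends holomorphically to a neighbourhood of the identity as $h\mapsto\tilde u_g(h(0,0))$. Taylor's formula for $h=\exp Y_-(\zeta)\exp Y_+(\xi)$ gives
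\[
\tilde u_g\Big(\frac{\xi}{1+\xi\cdot\zeta},\zeta\Big)=\sum_{i,l}U_{i,l}(g;\xi,\zeta),\qquad
U_{i,l}(g;\xi,\zeta)=\frac{\big(Y_-(\zeta)^lY_+(\xi)^iu\big)(g)}{i!\,l!}.
\]
The substitution $\xi=z/(1-z\cdot\zeta)$ yields \eqref{Polar}.

The images of the standard basis under $Y_+$ and $Y_-$ are mutually orthogonal in $\pL_\C$ and have length less than $1$. So \eqref{Schur}, applied in both variables, bounds the norm of $U_{i,i}$ by $\|\nabla^{2i}u\|/(d_i\,i!^2)$. Moreover $d_i\,i!\geq n^i$. The last assertion holds because a derivative along an element of $\gL_\C$ has integral zero over $\Gamma\backslash G$.
\end{proof}

Let $\alpha\neq0$ be a holomorphic $p$-form with values in $E_\rho$, where $p\geq1$. We normalize it such that the function $e$ in \eqref{Norm} has integral $1$, and we put
\[
u=e-1,\qquad R=N\binom np+N\binom n{p-1}=N\binom{n+1}p .
\]

\begin{prop}\label{PropRank}
For every $j\geq0$ one has
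\[
R^{-1/2}\leq d_j^{-1/2}+2^{p+j}\sum_{i=0}^j\frac{\|\nabla^{2i}u\|}{n^i\,i!}.
\]
\end{prop}

\begin{proof}
Apply \eqref{Norm} to the pull-back of $\alpha$ by $g$. It shows that $(1-z\cdot\zeta)^{-p}\tilde e_g(z,\zeta)$ is a sum of $R$ products of a holomorphic function of $z$ with a holomorphic function of $\zeta$. The same is then true for its part $H_g(z,\zeta)$ of bidegree $(j,j)$. Thus the operator on $L^2(S)$ with kernel $H_g(z,\bar w)$ has rank at most $R$. The absolute value of its trace is therefore at most $\sqrt R$ times its Hilbert--Schmidt norm:
\begin{equation}\label{Rank}
\Big|\int_SH_g(z,\bar z)\,dz\Big|\leq\sqrt R\,\|H_g\|_{L^2(S\times S)}.
\end{equation}
On the other hand, put $\gamma=\binom{p+j-1}{j}\geq1$. By Lemma \ref{LemPol},
\[
H_g(z,\zeta)=\gamma\,(z\cdot\zeta)^j+\sum_{i=0}^j\binom{p+j-1}{j-i}U_{i,i}(g;z,\zeta)\,(z\cdot\zeta)^{j-i}.
\]
So the mean of the trace over $\Gamma\backslash G$ equals $\gamma$. By \eqref{Schur} the norm of $(z\cdot\zeta)^j$ in $L^2(S\times S)$ is $d_j^{-1/2}$. Also $|z\cdot\zeta|\leq1$ on $S\times S$. Integrating \eqref{Rank} over $\Gamma\backslash G$, we obtain
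\[
\gamma\leq\sqrt R\Big(\gamma\,d_j^{-1/2}+2^{p+j}\sum_{i=0}^j\|U_{i,i}\|\Big).
\]
Now divide by $\gamma\sqrt R$ and use the estimate in Lemma \ref{LemPol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThComplex}]
Put $\ell=\log R$. The hypotheses give $\max(3,2^p)\leq R\leq2^{2n+1}$. Hence
\[
1<\ell\leq4(n-1),\qquad p\leq2\ell .
\]
Let $j=\lceil\exp(16)\,\ell\rceil$, so that $p\leq j\leq Cn$. The function $t\mapsto(1+j/t)^t$ is increasing. Therefore
\[
d_j=\prod_{i=1}^{n-1}\Big(1+\frac ji\Big)\geq\Big(1+\frac j{n-1}\Big)^{n-1}\geq\Big(1+\frac{4j}{\ell}\Big)^{\ell/4}\geq R^4\geq16R .
\]
Let $k=2j$. Then $T=32k(k+n)\leq Cnj$. Suppose that $\lambda_1(X)\geq\theta T$ with $\theta\geq1$. By Proposition \ref{PropConst} and Lemma \ref{LemComplex}, for $0\leq i\leq j$ we have
\[
\frac{\|\nabla^{2i}u\|}{n^i\,i!}\leq4^{p+1}\frac{(2T/n)^i}{i!}\,\theta^{-j}\|e\|\leq4^{p+1}\exp(2T/n)\,\theta^{-j}\|e\|\leq(C/\theta)^j\|e\| .
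\]
If $\theta$ is large, the case $i=0$ shows that $\|e\|\leq2$. Since $\sqrt R\leq\exp(j)$, Proposition \ref{PropRank} now gives $1\leq\frac14+(C/\theta)^j$. This is false for a sufficiently large absolute constant $\theta$. For this constant we conclude that $\lambda_1(X)<\theta T\leq Cn\log R$.
\end{proof}

\section{Kottwitz manifolds}\label{seckott}

We keep the notation $F$, $E$, $D$, $\bG$ of the introduction. Put $m=n+1$ and $\bU=\operatorname{U}(D,*)$, and let $\A$ be the ring of adeles of $F$. At almost all places $v$ of $F$ which split in $E$ one has $\bU(F_v)\cong\GL_m(F_v)$ and $\bG(F_v)\cong\SL_m(F_v)$.

We use the weak base change for these groups which Clozel established in his proof of property $(\tau)$ \cite{Clozel2}, see also \cite{HL}. Since $D$ is a division algebra of prime degree, it takes the following form.

\begin{thrm}[Clozel]\label{ThClozel}
Let $\pi'$ be an irreducible automorphic representation of $\bU(\A)$ which is not one-dimensional. Then there is a cuspidal automorphic representation of $\GL_m(\A_E)$ which is the base change of $\pi'$ at almost all places. In particular, $\pi'_v$ is generic for almost all places $v$ which split in $E$.
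\end{thrm}

This statement concerns only finite places. We transfer it to the real place by playing lower and upper bounds for multiplicities against each other, following Sarnak and Xue \cite{SX}. The estimate for the injectivity radius below is the analogue of that of Buser and Sarnak \cite{BuS} for quaternion algebras.

\begin{prop}\label{PropGap}
Every Kottwitz manifold $X$ of complex dimension $n$ satisfies $\lambda_1(X)\geq n^2/6$.
\end{prop}

\begin{proof}
Let $\lambda\in(0,n^2)$ be an eigenvalue, and write $\lambda=4s(n-s)$ with $0<s<n/2$. By strong approximation, $\lambda$ comes from an irreducible automorphic representation $\pi$ of $\bG(\A)$. Its archimedean component is non-trivial and spherical.

The quotient $\bU(F)\backslash\bU(\A)$ is compact and contains $\bG(F)\backslash\bG(\A)$ as a closed subset. So the restrictions of automorphic forms on $\bU$ are dense in the continuous functions on this subset. Hence $\pi$ is a constituent of the restriction of an automorphic representation $\pi'$ of $\bU(\A)$, and $\pi'$ is not one-dimensional. By Theorem \ref{ThClozel} we can fix a split place $v$ at which $\pi'_v$ is an unramified generic representation of $\GL_m(F_v)$, hence a full principal series representation.

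Let $q$ be the order of the residue field at $v$, and let $K_v(k)\subset\SL_m(F_v)$ be the principal congruence subgroup of level $k$. In the rest of the proof $k$ is large, volumes are Riemannian, and implied constants may depend on everything except $k$. The $K_v(k)$-invariants of a principal series have dimension at least $q^{km(m-1)/2}$. The restriction of $\pi'_v$ to $\SL_m(F_v)$ is a finite direct sum of $\GL_m(F_v)$-conjugates of $\pi_v$. Thus the $K_v(k)$-invariants of $\pi_v$ have dimension $\gg q^{km(m-1)/2}$.

Choose a compact open subgroup $K^v$ of the finite adelic points of $\bG$ away from $v$ which fixes a non-zero vector of $\pi$. Let $\Gamma_k=\bG(F)\cap K^vK_v(k)$, and let $X_k$ be the quotient of the ball by $\Gamma_k$. If $\mu_k$ is the multiplicity of $\lambda$ on $X_k$, strong approximation gives
\begin{equation}\label{Mult}
\mu_k\gg q^{km(m-1)/2},\qquad\vol(X_k)\ll q^{k(m^2-1)} .
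\end{equation}

Let $\gamma\in\Gamma_k$, $\gamma\neq1$, have translation length $t$. Since $D$ is a division algebra, the reduced norm of $\gamma-1$ is a non-zero integer of $E$. It is divisible by the $km$-th powers of both primes above $v$. So its norm to $\Q$ is at least $q^{2km}$. Under the two embeddings of $E$ above the non-compact place, one eigenvalue of $\gamma$ has modulus $\exp(t)$ and the others have modulus at most $1$. Under the remaining embeddings all eigenvalues have modulus $1$. It follows that $q^{2km}\ll\exp(2t)$. Hence $X_k$ is a manifold for large $k$, and its injectivity radius $r_k$ satisfies
\begin{equation}\label{Inj}
\exp(2r_k)\gg q^{km}.
\end{equation}

Let $\varphi$ be the radial eigenfunction on the ball with eigenvalue $\lambda$ and $\varphi(0)=1$. Let $I_k$ be the integral of $\varphi^2$ over the ball of radius $r_k$. At distance $r\geq1$ we have $\varphi\gg\exp(-2sr)$, and the area of the sphere is $\gg\exp(2nr)$. So \eqref{Inj} gives $I_k\gg q^{km(n-2s)}$.

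We now argue as DeGeorge and Wallach \cite{DW}. The radial average about $x$ of an eigenfunction $f$ on $X_k$ with eigenvalue $\lambda$ is $f(x)\varphi$. Thus $|f(x)|^2I_k\leq\int_{X_k}|f|^2$. This bounds the diagonal of the reproducing kernel of the eigenspace by $1/I_k$, so $\mu_k\leq\vol(X_k)/I_k$. We compare this with \eqref{Mult} and let $k\to\infty$. The result is
\[
\frac{m(m-1)}2\leq m^2-1-m(n-2s)=m-1+2ms .
\]
Therefore $s\geq\frac{n(n-1)}{4(n+1)}\geq\frac n{12}$, and $\lambda\geq2sn\geq n^2/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThKott}]
Let $0<c\leq1/2$. For $N\leq e^{cn}$ and $1\leq p\leq cn$ one has
\[
\log\left(N\binom{n+1}p\right)\leq cn\big(1+\log(6/c)\big).
\]
Let $C$ be the constant of Theorem \ref{ThComplex}, and choose $c$ so small that $Cc(1+\log(6/c))<1/6$. Then Theorem \ref{ThComplex} and Proposition \ref{PropGap} show that $H^0(X,\Omega^p\otimes E_\rho)=0$ whenever $\dim\rho\leq e^{cn}$ and $1\leq p\leq cn$. Since $n\geq1/c$, we may take $p=1$. Applied to $\rho$ and $\bar\rho$, this gives $H^1(\Gamma,\rho)=0$ and proves (1).

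Assertion (2) is the case of (1) in which $\rho$ is the permutation representation attached to the covering. An isometric action on a Euclidean space has a fixed point if the first cohomology with coefficients in its linear part vanishes. A representation $\rho$ is infinitesimally rigid if $H^1(\Gamma,\rho\otimes\bar\rho)=0$. So (3) follows from (1) as well.
\end{proof}

\end{document}
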